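\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{Rational approximation, carpets and a natural uniform algebra on the interval}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\widehat{\mathbb C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\Sier}{Sierpi\'nski}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\begin{document}
\maketitle

\begin{abstract}
In this paper we prove a classicalisation theorem for arbitrary compact plane
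sets $X$: a positive distance from a continuous function to $R(X)$ is the
supremum of its distances to the algebras $R(S)$, where $S\subseteq X$ is
homeomorphic to the \Sier\ carpet and $R(S)$ is essential. In particular, $X$
contains such a carpet whenever $R(X)\ne C(X)$. It need not contain a classical
Swiss cheese set. We also show that nothing similar holds for general uniform
algebras, by constructing a non-trivial, natural, normal, doubly generated
uniform algebra on $[0,1]$. This solves a problem of Gelfand, and gives a
polynomially convex arc in $\C^2$ on which polynomial approximation fails.
\end{abstract}

\section{Introduction and motivation}

Feinstein and Heath \cite{FH} showed that, if the discs deleted in a Swiss cheese
construction have a small enough sum of radii, then the remaining set contains a
copy $S$ of the \Sier\ carpet with $R(S)$ essential. They ended their paper with
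six questions on how far this phenomenon extends. We shall remove the hypothesis
on the radii, assuming only the necessary condition $R(X)\ne C(X)$
(Theorem~\ref{main}). Together with two constructions (Example~\ref{nodiscs} and
Theorem~\ref{interval}), this answers all six questions.

\subsection{Notation and standard facts}

A uniform algebra $A$ on a compact Hausdorff space $X$ is \emph{trivial} if
$A=C(X)$, and \emph{natural} if all its characters are evaluations at points of
$X$. It is \emph{normal} if, given disjoint closed subsets of $X$, some member of
$A$ is $1$ on the first and $0$ on the second. A uniform algebra which is normal
on $X$ is natural \cite[Theorem 27.3]{Stout}. We call $A$ \emph{essential} if
there is no non-empty open set $U$ such that $A$ contains every continuous
function vanishing off $U$. This is certainly the case if some annihilating
measure for $A$ has support $X$.

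For a compact plane set $X$, the algebra $R(X)$ is the closure in $C(X)$ of the
rational functions with poles off $X$. If $f$ is continuous on a set containing
$X$, we put
\[
d(f,X)=\dist(f|_X,R(X))
=\sup\Bigl\{\Bigl|\int f\,d\mu\Bigr|:\mu\perp R(X),\ \norm\mu\le1\Bigr\}.
\]
We write $m$ for area measure and $B(a,r)$ for the open disc with centre $a$ and
radius $r$. Derivatives are taken in the sense of distributions. The Cauchy
transform of a compactly supported measure $\mu$ is
$\hat\mu(\zeta)=\pi^{-1}\int(\zeta-z)^{-1}d\mu(z)$. The following facts are
standard (see \cite[Chapter 3]{Browder} and \cite[Chapter II]{Gamelin}).

\begin{prop}\label{cauchy}
Let $\mu$ be a compactly supported measure, let $X$ be a compact plane set, and
let $Q\subseteq X$ be the set of non-peak points for $R(X)$.
\begin{itemize}
\item[(a)] We have $\db\hat\mu=\mu$, and
$\int_E|\hat\mu|\,dm\le2m(E)^{1/2}\norm\mu$ for measurable $E$. If
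$h\in L^1(\C)$ has compact support and $\db h=\mu$, then $h=\hat\mu$ a.e.
\item[(b)] The measure $\mu$ is carried by $X$ and annihilates $R(X)$ if and only
if $\hat\mu=0$ a.e.\ off $X$. In that case $\hat\mu=0$ a.e.\ off $Q$, and
$u\mu=\db(u\hat\mu)$ for $u\in R(X)$.
\end{itemize}
\end{prop}

We also need Davie's theorem \cite{Davie}, in the form stated in \cite{GG}.

\begin{prop}\label{davie}
With $X$ and $Q$ as above, let $H$ be the weak-star closure of $R(X)$ in
$L^\infty(Q,m)$. For each $u\in H$ there are $u_n\in R(X)$ with
$\norm{u_n}_X\le\norm u$ and $u_n\to u$ a.e.\ on $Q$.
\end{prop}

\subsection{A survey of classicalisation}

A \emph{Swiss cheese} is a pair $\mathbf D=(\Delta,\mathcal D)$, where $\Delta$
is a closed disc and $\mathcal D$ is a countable family of open discs. Writing
$r(\cdot)$ for the radius, put
\[
X_{\mathbf D}=\Delta\setminus\bigcup\mathcal D,\qquad
\delta(\mathbf D)=r(\Delta)-\sum_{D\in\mathcal D}r(D).
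\]
Both $\mathbf D$ and the \emph{Swiss cheese set} $X_{\mathbf D}$ are called
\emph{classical} if $\delta(\mathbf D)>-\infty$ and the discs of $\mathcal D$
have pairwise disjoint closures lying in the interior of $\Delta$. The measure
$dz$ on the suitably oriented boundary circles then annihilates
$R(X_{\mathbf D})$, and this algebra is essential \cite[Theorem 1.8]{FH}. By the
Hartogs--Rosenthal theorem, $X_{\mathbf D}$ then has positive area. The
Feinstein--Heath classicalisation theorem \cite[Theorem 2.1]{FH} is the
following.

\begin{prop}\label{FHthm}
If $\delta(\mathbf D)>0$, then $X_{\mathbf D}\supseteq X_{\mathbf D'}$ for some
classical Swiss cheese $\mathbf D'$ with
$\delta(\mathbf D')\ge\delta(\mathbf D)$.
\end{prop}

Mason \cite{Mason} reproved this by transfinite induction. Feinstein, Morley and
Yang \cite{FMY} gave a proof by compactness, a version for annuli, and a version
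in which only the discs in prescribed regions are changed. All of these results
have hypotheses on sums of radii.

The number $\delta(\mathbf D)$ depends on the way in which the set is presented,
but it is a lower bound for an intrinsic quantity. Indeed, if
$\delta(\mathbf D)>0$ and $\mathbf D'$ has outer radius $r_0$ and deleted radii
$r_1,r_2,\dots$, then integrating $\bar z$ against $dz$ gives
\begin{equation}\label{delta}
d(\bar z,X_{\mathbf D})\ge
\frac{r_0^2-\sum_{n\ge1}r_n^2}{r_0+\sum_{n\ge1}r_n}
\ge\delta(\mathbf D')\ge\delta(\mathbf D).
\end{equation}
In our theorem the numbers $d(f,X)$ take over the role of $\delta$.

\subsection{The topology of spaces carrying uniform algebras}

Let $X$ be a compact plane set with $R(X)\ne C(X)$. Questions 3.1--3.3 of
\cite{FH} ask whether $X$ must contain a copy $S$ of the \Sier\ carpet, whether
$R(S)$ may be taken to be non-trivial, and whether $X$ must contain a classical
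Swiss cheese set. The answers are yes, yes and no.

Questions 3.4 and 3.5 ask whether a compact plane set, or a compact metric space,
which carries a non-trivial natural uniform algebra must contain a copy of the
carpet. Question 3.6 is the problem, posed by Gelfand \cite{Gelfand} in 1957, of
whether $[0,1]$ carries such an algebra. We show that it does, so that Questions
3.4 and 3.5 have negative answers.

The closest earlier results on Gelfand's problem known to us are these. Wermer's
arc \cite{Wermer} gives a non-trivial uniform algebra on $[0,1]$, and Feinstein
and Izzo \cite{FI} have found one which is regular on $[0,1]$, but these algebras
are not natural. Wilken \cite{Wilken} proved that every strongly regular uniform
algebra on $[0,1]$ is trivial. Izzo \cite{Izzo} obtained a non-trivial natural
uniform algebra on a one-dimensional, simply coconnected space, and noted that
the locally connected case remained open.

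\subsection{Carpets and decompositions of the sphere}

By a \emph{carpet} we mean a plane set homeomorphic to the \Sier\ carpet. A
\emph{continuum} is a non-empty, compact, connected set, possibly a singleton. On
the Riemann sphere $\Sph$, the symbol $\diam$ refers to the metric
$|z-w|(1+|z|^2)^{-1/2}(1+|w|^2)^{-1/2}$, which is at most $\min\{1,|z-w|\}$. We
use the following theorems of Whyburn \cite{Whyburn} and Moore \cite{Moore},
respectively.

\begin{prop}\label{whyburn}
Let $D_1,D_2,\dots$ be Jordan domains in $\Sph$ with pairwise disjoint closures
and dense union, such that $\diam D_n\to0$. Then $\Sph\setminus\bigcup D_n$ is
homeomorphic to the \Sier\ carpet.
\end{prop}

\begin{prop}\label{moore}
Suppose that a closed equivalence relation on $\Sph$ has more than one class, and
that each class is a continuum with connected complement. Then the quotient space
is a $2$-sphere.
\end{prop}

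We shall also use a routine consequence of Baire's theorem.

\begin{lem}\label{baire}
Let $F,T_1,T_2,\dots$ be compact, totally disconnected subsets of a $2$-sphere
$\Sigma$, and let $\mathcal V$ be a cover of $F$ by open subsets of $\Sigma$.
Then $F$ is covered by finitely many Jordan domains with pairwise disjoint
closures, such that each closure lies in a member of $\mathcal V$ and each
boundary misses $\bigcup T_k$.
\end{lem}

\begin{proof}
Without the condition on the boundaries this is classical
\cite[Chapter 13]{Moise}. Take such a cover, and let $J$ be the union of the
boundaries. In the completely metrisable group of homeomorphisms of $\Sigma$, the
set $\{\phi:\phi(T_k)\cap J=\emptyset\}$ is open. It is also dense. Indeed, given
$\phi$, cover $\phi(T_k)$ by finitely many small Jordan domains with disjoint
closures. Since $J$ is nowhere dense, the Schoenflies theorem gives a
homeomorphism of each closure, fixing its boundary, which moves the part of
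$\phi(T_k)$ inside it off $J$. Hence there are $\phi$ arbitrarily near the
identity with $\phi(T_k)\cap J=\emptyset$ for all $k$. Apply $\phi^{-1}$ to the
original cover.
\end{proof}

\section{Classicalisation of compact plane sets}

Our aim in this section is the following theorem.

\begin{thm}\label{main}
Let $X$ be a compact plane set, let $f\in C(X)$, and let $0\le c_0<d(f,X)$. Then
there is a carpet $S\subseteq X$ such that $R(S)$ is essential and $d(f,S)>c_0$.
\end{thm}

Since $d(f,S)\le d(f,X)$, the range of $c_0$ cannot be enlarged. Nor can we ask
for $d(f,S)=d(f,X)$. If $X$ is the closed unit disc then $d(\bar z,X)=1$, whereas
Alexander's inequality \cite{Alexander} gives
$d(\bar z,S)\le(m(S)/\pi)^{1/2}<1$ for each carpet $S\subseteq X$. By
(\ref{delta}), the theorem applies to all the sets in Proposition~\ref{FHthm}.
Its holes are Jordan domains rather than discs, and Example~\ref{nodiscs} will
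show that classical Swiss cheese sets are not available in this generality.

As in \cite{FH}, we shall amalgamate holes which touch. The cost of doing so will
be measured by the Cauchy transform of an annihilating measure. Fix $X$, $f$ and
$c$ with $c_0<c<d(f,X)$. Let $W$ be the Banach space of those $h\in L^1(\C)$
which vanish a.e.\ off $X$ and have $\db h\in L^1(\C)$, with norm
$\norm h_W=\norm h_1+\norm{\db h}_1$. If $h\in W$ and $\psi$ is locally
Lipschitz, then $\psi h\in W$ and $\db(\psi h)=\psi\,\db h+h\,\db\psi$.

The first lemma is essentially known (compare \cite{DGG,GG}). We deduce it from
Davie's theorem, using Vitushkin's localisation operator.

\begin{lem}\label{ac}
There is a non-zero $h\in W$ such that
\begin{equation}\label{good}
\re\int_X f\,\db h\,dm\ge c\norm{\db h}_1.
\end{equation}
\end{lem}

\begin{proof}
Let $Q$ and $H$ be as in Proposition~\ref{davie}. By duality, the distance from
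$f$ to $H$ in $L^\infty(Q)$ is the supremum of $|\int_Q fa\,dm|$ over those $a$
in the unit ball of $L^1(Q)$ which annihilate $R(X)$. The Cauchy transform of
such an $a$ lies in $W$. So it suffices to show that this distance is at least
$d(f,X)$, that is,
\begin{equation}\label{dist}
\Bigl|\int f\,d\mu\Bigr|\le\norm{f-g}_{L^\infty(Q)}\norm\mu
\qquad(g\in H,\ \mu\perp R(X)).
\end{equation}

Fix $\mu$. If a bounded sequence $(u_n)$ in $R(X)$ tends to $u$ a.e.\ on $Q$,
then $u_n\mu=\db(u_n\hat\mu)\to\db(u\hat\mu)$ as distributions. Thus $(u_n)$
converges weak-star in $L^\infty(|\mu|)$ to a function $\tilde u$, determined by
$\tilde u\mu=\db(u\hat\mu)$. By Davie's theorem, $H$ is an algebra and
$u\mapsto\tilde u$ is a linear contraction defined on all of $H$. The measure
$\tilde u\mu$ annihilates $R(X)$ and has Cauchy transform $u\hat\mu$. Hence, if
$(v_n)$ is a sequence of the same kind for $v\in H$, then
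\[
\tilde v\tilde u\mu=\lim v_n\tilde u\mu=\lim\db(v_nu\hat\mu)=\db(vu\hat\mu).
\]
So $u\mapsto\tilde u$ is multiplicative.

Let $\phi\in C_c^\infty(\C)$, and let $Vu$ be the Cauchy transform of
$1_Qu\,\db\phi\,dm$. This is a continuous function, bounded by a constant
multiple of $\norm u_{L^\infty(Q\cap\supp\phi)}$. If $u\in R(X)$ and
$\nu\perp R(X)$, then
\[
\int\phi u\,d\nu=-\int_Qu\hat\nu\,\db\phi\,dm=\int Vu\,d\nu,
\]
so that $\phi u-Vu\in R(X)$. For $u\in H$ and $(u_n)$ as above, $Vu_n\to Vu$
boundedly at every point. Therefore $v=\phi u-Vu$ belongs to $H$, and
$\tilde v=\phi\tilde u-Vu$. It follows that
\[
\norm{\phi\tilde u}_{L^\infty(|\mu|)}\le
C_\phi\norm u_{L^\infty(Q\cap\supp\phi)}\qquad(u\in H).
\]
Applying this to $u^k$, taking $k$th roots and letting $k\to\infty$, we see that
$|\tilde u|\le\norm u_{L^\infty(Q\cap\supp\phi)}$ holds $|\mu|$-a.e.\ on
$\{\phi=1\}$. Now take $u=g-f(x)$, where $x\in X$, and let $\phi$ equal $1$ near
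$x$ and have small support. The uniform continuity of $f$ gives
$|\tilde g-f|\le\norm{g-f}_{L^\infty(Q)}$ $|\mu|$-a.e. Since
$\int\tilde g\,d\mu=0$, this proves (\ref{dist}).
\end{proof}

For closed $K\subseteq\Sph$ and $t>0$, let
$N_t(K)=\bigcup_{a\in K\cap\C}B(a,t)$. Using Euclidean distance, put
\[
\chi_{K,t}(z)=\min\bigl\{1,\max\{0,\,t^{-1}\dist(z,K\cap\C)-1\}\bigr\}.
\]
This function is $0$ on $N_t(K)$, is $1$ off $N_{2t}(K)$, and is
$t^{-1}$-Lipschitz.

\begin{dfn}
Let $h\in W$. A closed set $K\subseteq\Sph$ is \emph{negligible} (for $h$) if
\[
\lim_{t\to0}\frac1t\int_{N_t(K)}|h|\,dm=0.
\]
\end{dfn}

Closed subsets and finite unions of negligible sets are negligible. So is any
closed set near which $h$ vanishes a.e.

\begin{lem}\label{cut}
Let $h\in W$.
\begin{itemize}
\item[(a)] Every singleton is negligible.
\item[(b)] If $K$ is negligible, then $h=\db h=0$ a.e.\ on $K$, and
$\chi_{K,t}h\to h$ in $W$ as $t\to0$.
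\item[(c)] If $K$ is negligible and $\Omega$ is a component of
$\Sph\setminus K$, then $\db(1_\Omega h)=1_\Omega\db h$.
\end{itemize}
\end{lem}

\begin{proof}
(a) The case of $\infty$ is trivial. For $a\in\C$, the quantity
$t^{-1}\int_{B(a,t)}|\zeta-z|^{-1}dm(\zeta)$ is at most $2\pi$, and tends to $0$
with $t$ if $z\ne a$. Since $h$ is the Cauchy transform of $\db h\in L^1$,
dominated convergence applies.

(b) Clearly $h=0$ a.e.\ on $K$, so $\chi_{K,t}h\to h$ in $L^1$. Also
$\norm{h\,\db\chi_{K,t}}_1\to0$, so
$\db(\chi_{K,t}h)\to1_{\C\setminus K}\db h$ in $L^1$. This limit must equal
$\db h$.

(c) Argue in the same way with the locally Lipschitz functions
$1_\Omega\chi_{K,t}$.
\end{proof}

The next lemma allows arbitrarily many large holes to be amalgamated at once. The
approximation to the Cauchy kernel in its proof is Mergelyan's (see
\cite[Lemma 20.2]{Rudin}).

\begin{lem}\label{large}
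Let $h\in W$ and $\eta>0$. Let $L(\eta)$ be the closure of the union of all
negligible continua $K$ with $\diam K\ge\eta$. Then $L(\eta)$ is negligible.
\end{lem}

\begin{proof}
Write $L=L(\eta)$ and $k_t(z)=\min\{|z|^{-1},t^2|z|^{-3}\}$. Below, $C$ denotes
absolute constants. We claim that, for $0<t<\eta/2$,
\begin{equation}\label{merg}
|h|\le C\,k_t*|\db h|\quad\text{a.e.\ on }N_t(L).
\end{equation}
The set $N_t(L)$ is a countable union of sets $N_t(K)$, with $K$ as in the
statement, so we may work on one of these. Let $s>0$ and $u=\chi_{K,s}h$. Then
$u$ vanishes a.e.\ on a connected open neighbourhood $U$ of $K$ in $\Sph$.

Let $\zeta\in N_t(K)$, and choose $a\in K$ with $|a-\zeta|<t$. As
$K\not\subseteq\overline{B(a,t)}$, there is an arc
$E\subseteq U\cap\overline{B(a,t)}$ joining $a$ to $\partial B(a,t)$. Note that
$E\subseteq B(\zeta,2t)$. Let $g$ map $\Sph\setminus E$ conformally onto the unit
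disc, with
\[
g(z)=\frac{\alpha}{z-\zeta}+\frac{\beta}{(z-\zeta)^2}+\cdots
\]
near $\infty$. Koebe's theorem gives $|\alpha|\ge t/4$, and Cauchy's estimate
gives $|\beta|\le4t^2$. Thus $G=g/\alpha-\beta g^2/\alpha^3$ satisfies
$|G|\le C/t$, and $G(z)=(z-\zeta)^{-1}+O(|z|^{-3})$ at $\infty$. Applying the
maximum principle to $(z-\zeta)^3(G(z)-(z-\zeta)^{-1})$ on $|z-\zeta|\ge2t$, we
obtain
\[
|G(z)-(z-\zeta)^{-1}|\le Ck_t(z-\zeta)\qquad(z\notin E).
\]
Since $G$ is holomorphic near the support of $u$, we have $\int G\,\db u\,dm=0$.
By Proposition~\ref{cauchy}(a), then, $|u|\le Ck_t*|\db u|$ a.e.\ on $N_t(K)$.
Letting $s\to0$ and using Lemma~\ref{cut}(b) proves (\ref{merg}).

Now $t^{-1}k_t(z)=t^{-2}k_1(z/t)$ and $\norm{k_1}_1=4\pi$, so
$t^{-1}k_t*|\db h|\to4\pi|\db h|$ in $L^1$. Hence (\ref{merg}) shows first that
$h=0$ a.e.\ on $L$, and then that
\[
\frac1t\int_{N_t(L)}|h|\,dm\le
C\int_{N_t(L)\setminus L}t^{-1}k_t*|\db h|\,dm\longrightarrow0,
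\]
because the sets $N_t(L)\setminus L$ decrease to the empty set.
\end{proof}

\begin{lem}\label{minimal}
There is a non-zero $h\in W$ satisfying (\ref{good}) such that, whenever $K$ is
negligible for $h$, the function $h$ vanishes a.e.\ off a single component of
$\Sph\setminus K$.
\end{lem}

\begin{proof}
Let $v$ be a function given by Lemma~\ref{ac}. Let $\mathcal E$ be the family of
measurable sets $E\subseteq X$, taken modulo null sets, such that $1_Ev\ne0$,
$\db(1_Ev)=1_E\db v$, and $1_Ev$ satisfies (\ref{good}). Then $X\in\mathcal E$.

Choose $\phi\in C_c^\infty(\C)$ with $|f-\phi|\le c/2$ on $X$. For
$E\in\mathcal E$ and $u=1_Ev$, Proposition~\ref{cauchy}(a) gives
\[
0<\frac c2\norm{\db u}_1\le\Bigl|\int\phi\,\db u\,dm\Bigr|
=\Bigl|\int u\,\db\phi\,dm\Bigr|
\le2\norm{\db\phi}_\infty\,m(\{u\ne0\})^{1/2}\norm{\db u}_1.
\]
So $m(E\cap\{v\ne0\})$ is bounded away from zero on $\mathcal E$. Given a chain
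in $\mathcal E$, choose a decreasing sequence in it whose areas tend to the
infimum over the chain. The intersection of this sequence is a lower bound for
the chain, and lies in $\mathcal E$ by the last estimate and dominated
convergence. Zorn's lemma provides a minimal $E\in\mathcal E$. Put $h=1_Ev$.

Let $K$ be negligible for $h$. By Lemma~\ref{cut}, each side of (\ref{good}) is
the sum of the corresponding quantities for the functions $1_\Omega h$, where
$\Omega$ runs over the components of $\Sph\setminus K$. Therefore some non-zero
$1_\Omega h$ satisfies (\ref{good}). Then $E\cap\Omega\in\mathcal E$, and
minimality gives $h=1_\Omega h$.
\end{proof}

From now on $h$ is as in Lemma~\ref{minimal}. For $x\in\Sph$, let $K(x)$ be the
union of the negligible continua containing $x$.

\begin{lem}\label{decomp}
The sets $K(x)$ are negligible continua, and are the classes of an equivalence
relation satisfying the hypotheses of Proposition~\ref{moore}. The set $L(\eta)$
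is the union of the classes of diameter at least $\eta$.
\end{lem}

\begin{proof}
If $K(x)\ne\{x\}$, choose a negligible continuum $K_0\ni x$ of diameter $\eta>0$.
For every negligible continuum $K\ni x$ we have $K\cup K_0\subseteq L(\eta)$. By
Lemma~\ref{large}, $\overline{K(x)}$ is a negligible continuum, and so equals
$K(x)$. Thus the sets $K(x)$ are exactly the maximal negligible continua, and
they partition $\Sph$. There is more than one of them, since $h\ne0$.

Any sequence of classes of diameter at least $\eta$ has a subsequence converging
in the Hausdorff metric. The limit is a continuum of diameter at least $\eta$. It
lies in $L(\eta)$, so is negligible and lies in one class. This proves that the
relation is closed, and also the assertion about $L(\eta)$.

Finally, let $K$ be a class, and let $\Omega$ be the component of
$\Sph\setminus K$ off which $h$ vanishes. Then $K'=\Sph\setminus\Omega$ is a
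continuum containing $K$, and $N_t(K')\cap\Omega\subseteq N_t(K)$ since
$\partial\Omega\subseteq K$. Hence $K'$ is negligible, and $K'=K$.
\end{proof}

Call a set \emph{saturated} if it is a union of classes. Choose a dense sequence
$(a_n)$ in $\C$, and put
\[
M_n=L(2^{-n})\cup K(a_1)\cup\dots\cup K(a_n),\qquad M=\bigcup_{n\ge1}M_n.
\]
Each $M_n$ is saturated and negligible. The set $M$ is dense and contains every
class which is not a singleton. In particular, $M$ contains every point near
which $h$ vanishes a.e., and so it contains $\Sph\setminus X$.

\begin{lem}\label{cover}
Let $F$ be a saturated negligible set, all of whose classes have diameter less
than $\eta$, and let $O\supseteq F$ be open. Then $F$ is covered by finitely many
saturated Jordan domains of diameter less than $\eta$, whose closures are
pairwise disjoint and lie in $O$, and whose boundaries miss $M$.
\end{lem}

\begin{proof}
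Let $q:\Sph\to\Sigma$ be the quotient map. By Moore's theorem $\Sigma$ is a
sphere. The map $q$ is closed and has connected fibres, so preimages of continua
are continua. As a negligible continuum lies in one class, $q(F)$ and the sets
$q(M_n)$ are totally disconnected. Also, since $q$ is closed, each point of
$q(F)$ has an open neighbourhood whose preimage lies in $O$ and has diameter less
than $\eta$. Apply Lemma~\ref{baire} to $q(F)$, these neighbourhoods and the sets
$q(M_n)$.

Let $G$ be one of the resulting domains. The fibres over $\partial G$ are
singletons, so $q^{-1}(\partial G)$ is a Jordan curve. Its complement is the
disjoint union of the non-empty open sets $q^{-1}(G)$ and
$q^{-1}(\Sigma\setminus\overline G)$, which are therefore its two complementary
domains. The sets $q^{-1}(G)$ are as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By (\ref{good}), there is $\eps>0$ such that
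\begin{equation}\label{open}
\re\int_X f\,\db u\,dm>c_0\norm{\db u}_1
\qquad(u\in W,\ \norm{u-h}_W\le\eps).
\end{equation}
Let $B_1,B_2,\dots$ be open discs forming a base for the topology of $\C$. We
construct finite families $\mathcal D_n$ of saturated Jordan domains, increasing
with $n$, and bounded Lipschitz functions $\psi_n\ge0$ on $\C$. We start with
$\mathcal D_0=\emptyset$ and $\psi_0=1$. Writing $h_n=\psi_nh$, we require the
following for $n\ge1$.
\begin{itemize}
\item[(i)] The domains in $\mathcal D_n$ cover $M_n$, their closures are pairwise
disjoint, and their boundaries miss $M$.
\item[(ii)] The domains in $\mathcal D_n\setminus\mathcal D_{n-1}$ have diameter
less than $2^{2-n}$.
\item[(iii)] The zero set of $\psi_n$ is
$\C\cap\bigcup_{D\in\mathcal D_n}\overline D$.
\item[(iv)] $\norm{h_n-h_{n-1}}_W\le2^{-n}\eps_n$, where $\eps_n$ is the least
non-zero number among $\eps$ and the integrals $\int_{B_j}|h_j|\,dm$
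$(1\le j<n)$.
\end{itemize}

Suppose that stage $n-1$ is complete, and let
$F=M_n\setminus\bigcup\mathcal D_{n-1}$. If $F$ is empty we change nothing.
Otherwise, $F$ is closed, saturated and negligible, it misses the closures of the
earlier domains, and its classes have diameter less than $2^{2-n}$. It is also
negligible for $h_{n-1}$, so we may choose $t$ with
\[
\norm{\chi_{F,t}h_{n-1}-h_{n-1}}_W<2^{-n}\eps_n.
\]
The set $F\cup N_t(F)$ is open in $\Sph$, because $K(\infty)$ is a neighbourhood
of $\infty$. Remove the closures of the earlier domains from it to obtain an open
set $O\supseteq F$. Form $\mathcal D_n$ by adjoining the domains given by
Lemma~\ref{cover}, with $\eta=2^{2-n}$. Let $\rho$ be the distance, in the metric
of $\Sph$, to the union of the new domains, and set
\[
\psi_n=(\chi_{F,t}+\theta\rho)\psi_{n-1}.
\]
For small $\theta>0$, conditions (i)--(iv) hold.

Let $S$ be the complement in $\Sph$ of the union of all the domains. Then
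$S\cap M=\emptyset$, so $S\subseteq X$ and $S$ has empty interior. There are
infinitely many domains, since finitely many disjoint closed Jordan discs cannot
cover $\Sph$. By Proposition~\ref{whyburn}, $S$ is a carpet.

By (iv), $(h_n)$ converges in $W$ to some $u$ with $\norm{u-h}_W\le\eps$. By
(iii), $u=0$ a.e.\ off $S$. Thus $\mu=\db u\,dm$ is carried by $S$ and
annihilates $R(S)$, and (\ref{open}) gives $d(f,S)>c_0$.

It remains to show that $\supp\mu=S$. Suppose that $B_j$ meets $S$. Then
$B_j\cap S$ contains a carpet, so is not contained in a finite union of disjoint
Jordan curves. Hence there is $x\in B_j\cap S$ with $\psi_j(x)>0$. Since
$x\notin M$, the function $h$ does not vanish a.e.\ near $x$, and so
$\int_{B_j}|h_j|\,dm>0$. By (iv), $\int_{B_j}|u|\,dm>0$. If $\mu$ vanished on
$B_j$, then $u$ would agree a.e.\ on $B_j$ with a holomorphic function. That
function would vanish on the non-empty open set $B_j\setminus S$, and hence on
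$B_j$, a contradiction. So $R(S)$ is essential.
\end{proof}

A \emph{universal plane curve} is a one-dimensional compact plane set containing
a homeomorphic copy of every compact plane set with empty interior. Carpets have
this property, by a theorem of \Sier\ (see \cite[Section 1.4]{FH}). We therefore
obtain the following, whose last assertion extends \cite[Corollary 2.8]{FH}.

\begin{cor}
Let $X$ be a compact plane set. A function $f\in C(X)$ belongs to $R(X)$ if and
only if $f|_S\in R(S)$ for every carpet $S\subseteq X$. If $R(X)\ne C(X)$, then
$X$ contains a carpet $S$ with $R(S)$ essential. If, in addition, $X$ has empty
interior, then $X$ is a universal plane curve.
\end{cor}

Normality, and the absence of non-zero bounded point derivations, pass from
$R(X)$ to $R(S)$ \cite[Proposition 2.2]{FH}.

We now consider what can be done with round holes. For cheeses with a finite sum
of radii, the exact condition is that the area be positive.

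\begin{prop}\label{round}
Let $\mathbf D=(\Delta,\mathcal D)$ be a Swiss cheese with
$\delta(\mathbf D)>-\infty$. For almost every $x\in X_{\mathbf D}$, the sum of
the radii of those discs in $\mathcal D$ which meet $B(x,r)$ is $O(r^2)$ as
$r\to0$. Consequently $X_{\mathbf D}$ contains a classical Swiss cheese set if
and only if it has positive area.
\end{prop}

\begin{proof}
Let the discs be $B(b_n,r_n)$. Almost every $x\in X_{\mathbf D}$ lies in none of
their closures and, as $\sum r_n^2<\infty$, in only finitely many of the discs
$B(b_n,2r_n)$. For such $x$ and small $r$, each disc meeting $B(x,r)$ satisfies
$|x-b_n|<r+r_n\le r+|x-b_n|/2$, so has its centre in $B(x,2r)$. Let $\nu$ be the
finite measure placing mass $r_n$ at $b_n$ for each $n$. By the differentiation
theorem, $\nu(B(x,2r))=O(r^2)$ for almost every $x$. This proves the first
assertion.

If the area is positive, choose such an $x$ in the interior of $\Delta$. For
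small $r$, Proposition~\ref{FHthm} applies to $\overline{B(x,r)}$ and the discs
meeting it. The converse holds because classical Swiss cheese sets have positive
area.
\end{proof}

\begin{ex}\label{nodiscs}
There is a compact plane set $X$ with $R(X)\ne C(X)$ which contains no classical
Swiss cheese set.
\end{ex}

\begin{proof}
Let $\gamma$ denote analytic capacity and let $\mathbb D=B(0,1)$. Tolsa's theorem
\cite{Tolsa} states that $\gamma(\bigcup E_j)\le C\sum\gamma(E_j)$ for Borel sets
$E_j$, with $C$ absolute. Vitushkin's theorem \cite[Chapter VIII]{Gamelin} states
that $R(X)=C(X)$ if and only if $\gamma(U\setminus X)=\gamma(U)$ for all bounded
open $U$. Let $G\subseteq[0,1]^2$ be the four-corner Cantor set, which has
positive length and $\gamma(G)=0$ \cite{Garnett}. There is $\kappa>0$ such that
the radii of any family of discs covering $G$ have sum at least $\kappa$.

Enumerate as $G_1,G_2,\dots$ the sets $a+sG$, where $a\in\mathbb Q+i\mathbb Q$
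and $s>0$ is rational. By outer regularity of $\gamma$ on compact sets, there are
open sets $U_j\supseteq G_j$ with $C\sum\gamma(U_j)<1$. Put
$X=\overline{\mathbb D}\setminus\bigcup U_j$. Then
$\gamma(\mathbb D\setminus X)<1=\gamma(\mathbb D)$, so $X$ is non-empty and
$R(X)\ne C(X)$.

Suppose that $X_{\mathbf D}\subseteq X$, with $\mathbf D=(\Delta,\mathcal D)$
classical. Every disc $B(x,r)\subseteq\Delta$ contains some $G_j$ with $s>r/2$,
and this $G_j$ is covered by $\mathcal D$. So the discs meeting $B(x,r)$ have sum
of radii at least $\kappa r/2$. As $X_{\mathbf D}$ has positive area, this
contradicts Proposition~\ref{round}.
\end{proof}

\section{A natural uniform algebra on the interval}

The presence of a carpet is special to the algebras $R(X)$, as the following
theorem shows. Its proof is independent of the previous section.

\begin{thm}\label{interval}
There is a natural, normal, essential uniform algebra $A$ on $[0,1]$ which is
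generated by two functions and has a non-zero bounded point derivation at each
dyadic rational. In particular, $A\ne C([0,1])$.
\end{thm}

The algebra will be the closure of a space of piecewise polynomial functions of a
Peano curve. Adjacent pieces agree only to finite order, and this gives
normality. The orders increase so quickly that a bounded function behaves almost
as though its pieces were analytic continuations of one another, and this gives
the derivations.

Let $\mathcal I_n$ be the family of intervals $[k2^{-n},(k+1)2^{-n}]$, where
$0\le k<2^n$. Members of $\bigcup_{n\ge0}\mathcal I_n$ are \emph{dyadic
intervals}. We first construct the curve.

\begin{lem}\label{peano}
There are a continuous map $z:[0,1]\to\C$ and open rectangles $\Omega_I$, indexed
by the dyadic intervals, with the following properties. If $I=[s,t]$ has halves
$I'=[s,u]$ and $I''=[u,t]$, then
\begin{itemize}
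\item[(a)] $\Omega_I=\Omega_{I'}\cup\Omega_{I''}$ and
$z(u)\in\Omega_{I'}\cap\Omega_{I''}$;
\item[(b)] $z(s)\in\Omega_{I'}\setminus\overline{\Omega_{I''}}$ and
$z(t)\in\Omega_{I''}\setminus\overline{\Omega_{I'}}$;
\item[(c)] $z(I)=\overline{\Omega_I}$.
\end{itemize}
\end{lem}

\begin{proof}
A \emph{marked rectangle} is a triple $(\Omega,p,q)$, where $\Omega$ is an open
rectangle with sides parallel to the axes, and $p,q\in\Omega$ differ in both real
and imaginary part. To \emph{split} it, choose a closed horizontal or vertical
strip of positive width with $p$ and $q$ strictly on opposite sides. The interior
of the strip is the intersection of open half-planes $P'\ni p$ and $P''\ni q$.
Put $\Omega'=\Omega\cap P'$ and $\Omega''=\Omega\cap P''$, and choose
$a\in\Omega'\cap\Omega''$ so that $(\Omega',p,a)$ and $(\Omega'',a,q)$ are marked
rectangles.

Two rounds of splitting can produce four rectangles, each of at most $2/3$ of the
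original width. To see this, take a vertical line $\ell$ through the open middle
third of $\Omega$, missing $p$ and $q$. If $\ell$ separates $p$ from $q$, split
with a thin strip about $\ell$, and carry out the second round in any way.
Otherwise, split with a horizontal strip, choosing $a$ on the other side of
$\ell$ from $p$ and $q$, and then split both pieces with thin strips about
$\ell$. Heights can be reduced similarly.

Assign any marked rectangle to $[0,1]$, and split repeatedly, reducing widths and
heights in turn. This assigns a marked rectangle $(\Omega_I,p_s,p_t)$ to each
dyadic interval $I=[s,t]$, and the diameters of the rectangles for
$I\in\mathcal I_n$ tend uniformly to zero. For $t\in[0,1]$, choose nested
intervals $I_n\in\mathcal I_n$ containing $t$, and let $z(t)$ be the point of
$\bigcap\overline{\Omega_{I_n}}$. If $t$ is dyadic then every choice gives $p_t$,
so $z$ is well defined and (a) and (b) hold. We have
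$z(I)\subseteq\overline{\Omega_I}$, so $z$ is continuous. Each point of
$\overline{\Omega_I}$ lies in $\overline{\Omega_{I'}}$ or
$\overline{\Omega_{I''}}$, and iterating this gives (c).
\end{proof}

Let $N_1,N_2,\dots$ be integers, each at least $2$. If $t\in(0,1)$ is an odd
multiple of $2^{-k}$, put $N(t)=N_k$.

\begin{dfn}
Let $H_n$ be the space of families $g=(g_I)_{I\in\mathcal I_n}$, with $g_I$
bounded and holomorphic on $\Omega_I$, such that $g_I-g_J$ vanishes to order at
least $N(t)$ at $z(t)$ whenever distinct $I,J\in\mathcal I_n$ have a common
endpoint $t$. Put $\norm g=\max_I\sup_{\Omega_I}|g_I|$. If $t$ is an endpoint of
$I\in\mathcal I_n$, put
\[
\Lambda_tg=g_I'(z(t)),\qquad
c_n(t)=\sup\{|\Lambda_tg|:g\in H_n,\ \norm g\le1\}.
\]
\end{dfn}

Note that $z(t)$ is an interior point of both $\Omega_I$ and $\Omega_J$. The
value $\Lambda_tg$ does not depend on the choice of $I$, since $N(t)\ge2$, and
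$c_n(t)$ is finite by Cauchy's estimate. The space $H_n$ depends only on
$N_1,\dots,N_n$.

\begin{lem}\label{montel}
Let $n\ge0$ and fix $N_1,\dots,N_n$. If $N_{n+1}$ is large enough, then
$c_{n+1}(t)\le c_n(t)+2^{-n}$ for every endpoint $t$ of an interval in
$\mathcal I_n$.
\end{lem}

\begin{proof}
Suppose not. Then there are one such $t$, a sequence of values of $N_{n+1}$
tending to infinity, and corresponding families $g^{(k)}$ of norm at most $1$
with $|\Lambda_tg^{(k)}|>c_n(t)+2^{-n}$. By Montel's theorem we may suppose that
$g^{(k)}_J\to g_J$ locally uniformly on $\Omega_J$ for each
$J\in\mathcal I_{n+1}$.

Let $I\in\mathcal I_n$ have halves $I'$, $I''$ and midpoint $u$. Then
$g_{I'}-g_{I''}$ vanishes to infinite order at $z(u)$, and hence throughout the
convex open set $\Omega_{I'}\cap\Omega_{I''}$. By Lemma~\ref{peano}(a), the two
functions combine to give a holomorphic function $g_I$ on $\Omega_I$, bounded by
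$1$. The conditions at the common endpoints of intervals in $\mathcal I_n$ do not
depend on $k$, and pass to the limit. So $g=(g_I)_{I\in\mathcal I_n}$ lies in the
unit ball of $H_n$, and $|\Lambda_tg|\ge c_n(t)+2^{-n}$. This contradicts the
definition of $c_n(t)$.
\end{proof}

Choose $N_1,N_2,\dots$ successively according to this lemma. Then
\begin{equation}\label{bounded}
\sup_nc_n(t)<\infty\quad\text{for each dyadic rational }t\in[0,1],
\end{equation}
the supremum being over those $n$ for which $c_n(t)$ is defined.

Let $A_n$ consist of those $g\in H_n$ for which every $g_I$ is a polynomial. We
identify $g$ with the continuous function on $[0,1]$ which equals $g_I\circ z$ on
$I$. By Lemma~\ref{peano}(c), this function determines the $g_I$, and its
supremum norm is $\norm g$. Each $A_n$ is an algebra containing $1$ and $z$.
Using the same polynomial on both halves of each interval shows that
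$A_n\subseteq A_{n+1}$, and this inclusion respects the functionals $\Lambda_t$.
We let $A$ be the closure of $\bigcup A_n$ in $C([0,1])$.

The next definition and two lemmas are needed only to find a second generator.

\begin{dfn}
An element $w\in A_n$ is \emph{$n$-separating} if, for all distinct
$I,J\in\mathcal I_n$, the polynomial $w_I-w_J$ is non-zero and has no zeros in
$\overline{\Omega_I}\cap\overline{\Omega_J}$, apart from a zero of order exactly
$N(t)$ at $z(t)$ when $I$ and $J$ have a common endpoint $t$.
\end{dfn}

\begin{lem}\label{perturb}
Every $n$-separating function is a uniform limit of $(n+1)$-separating functions.
\end{lem}

\begin{proof}
Let $w$ be $n$-separating. For each $I=[s,t]\in\mathcal I_n$, with halves
$I'=[s,u]$ and $I''=[u,t]$, choose polynomials such that
\[
v_{I''}(\zeta)-v_{I'}(\zeta)=(\zeta-z(u))^{N(u)},
\]
$v_{I'}$ vanishes to order at least $N(s)$ at $z(s)$, and $v_{I''}$ vanishes to
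order at least $N(t)$ at $z(t)$. (Omit the condition at an endpoint equal to $0$
or $1$.) This is possible by Hermite interpolation, as $z(s)\ne z(t)$. We obtain
$v\in A_{n+1}$.

Consider $w+\theta v$, for small $\theta>0$. The required condition clearly holds
for the two halves of one interval. Let $I_1$ and $J_1$ be halves of distinct
$I,J\in\mathcal I_n$. The corresponding difference of polynomials tends to
$w_I-w_J$ as $\theta\to0$, so is non-zero for small $\theta$. If $I_1$ and $J_1$
are disjoint, then Lemma~\ref{peano}(b) shows that $w_I-w_J$ has no zeros on the
compact set $\overline{\Omega_{I_1}}\cap\overline{\Omega_{J_1}}$, and this
persists for small $\theta$. If they have a common endpoint $t$, the same
argument applies after division by $(\zeta-z(t))^{N(t)}$.
\end{proof}

\begin{lem}\label{generate}
If $w$ is $n$-separating, then every $g\in A_n$ is a uniform limit of polynomials
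in $z$ and $w$.
\end{lem}

\begin{proof}
For $I\in\mathcal I_n$, put
\[
\Gamma_I=\{(\zeta,w_I(\zeta)):\zeta\in\overline{\Omega_I}\},\qquad
\pi_I=\prod_{J\in\mathcal I_n\setminus\{I\}}(w_I-w_J).
\]
Let $Z$ be the finite set of all points $(\zeta,w_I(\zeta))\in\Gamma_I$ with
$\pi_I(\zeta)=0$, as $I$ varies. A point $x\in Z$ lies either on just one graph
$\Gamma_I$, or on just two, $\Gamma_I$ and $\Gamma_J$. In the second case $I$ and
$J$ have a common endpoint $t$, and $x$ has first coordinate $z(t)$. In the two
cases define $\Phi_x(\zeta,y)$ to be, respectively,
\[
g_I(\zeta)\qquad\text{and}\qquad
g_I(\zeta)+(y-w_I(\zeta))\frac{g_J(\zeta)-g_I(\zeta)}{w_J(\zeta)-w_I(\zeta)}.
\]
By the conditions on the orders of vanishing, $\Phi_x$ is holomorphic near $x$.
For each $I$ with $x\in\Gamma_I$ we have $\Phi_x(\zeta,w_I(\zeta))=g_I(\zeta)$
near the first coordinate of $x$.

Choose a polynomial $P$ on $\C^2$ which agrees with $\Phi_x$ at each $x\in Z$ to
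an order exceeding the degrees of all the $\pi_I$. Then
$(g_I(\zeta)-P(\zeta,w_I(\zeta)))/\pi_I(\zeta)$ is holomorphic near
$\overline{\Omega_I}$. By Runge's theorem we may approximate it uniformly on
$\overline{\Omega_I}$ by a polynomial $q_I$. On each $I$, the function
\[
P(z,w)+\sum_{K\in\mathcal I_n}q_K(z)
\prod_{J\in\mathcal I_n\setminus\{K\}}(w-w_J(z))
\]
equals $P(z,w_I(z))+q_I(z)\pi_I(z)$. It is therefore as close to $g$ as we wish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{interval}]
First we show that $A$ is normal. Let $E,F\subseteq[0,1]$ be disjoint, non-empty
closed sets, and choose $n$ with $2^{1-n}<\dist(E,F)$. Put $e(t)=1$ at the
endpoints of those intervals in $\mathcal I_n$ which meet $E$, and $e(t)=0$ at
all the other endpoints. For $I=[s,t]\in\mathcal I_n$, let $g_I$ be the constant
$e(s)$ if $e(s)=e(t)$. Otherwise, use Hermite interpolation to choose a
polynomial $g_I$ such that $g_I-e(s)$ and $g_I-e(t)$ vanish to order at least
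$\max_{k\le n}N_k$ at the distinct points $z(s)$ and $z(t)$, respectively. Then
$g\in A_n$, with $g=1$ on $E$ and $g=0$ on $F$. So $A$ separates points and is a
normal uniform algebra on $[0,1]$. It is therefore natural.

Next, let $t$ be a dyadic rational. By (\ref{bounded}), $\Lambda_t$ is bounded on
$\bigcup A_n$, and so extends continuously to $A$. It satisfies
$\Lambda_t(gk)=g(t)\Lambda_tk+k(t)\Lambda_tg$ and $\Lambda_tz=1$, so it is a
non-zero bounded point derivation at $t$.

Suppose that $A$ contains all continuous functions vanishing off some non-empty
open set $U$. Choose a dyadic rational $t\in U$ and such a function $k$ with
$k(t)=1$, and put $g=(z-z(t))k$. Then $\Lambda_tg=1$. However, $g$ is the product
of $|g|^{1/2}$ and $g/|g|^{1/2}$ (taken to be $0$ where $g=0$). Both factors lie
in $A$ and vanish at $t$, so $\Lambda_tg=0$. This contradiction shows that $A$ is
essential.

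Finally, choose a dense sequence $(f_j)$ in $A$ with $f_j\in A_j$. We construct
$n$-separating functions $w_n$, and nested closed balls
$\mathcal B_n\subseteq A$ with centres $w_n$ and positive radii tending to zero.
Start with $w_0=0$ and the unit ball. Given $w_{n-1}$, Lemma~\ref{perturb}
provides $w_n$ in the interior of $\mathcal B_{n-1}$. By Lemma~\ref{generate},
there are polynomials $P_{n,j}$ such that
\[
\norm{P_{n,j}(z,w)-f_j}<1/n\qquad(1\le j\le n)
\]
when $w=w_n$. Take $\mathcal B_n\subseteq\mathcal B_{n-1}$, of radius less than
$1/n$, so small that these inequalities hold for all $w\in\mathcal B_n$. If $w$
is the point of $\bigcap\mathcal B_n$, then $z$ and $w$ generate $A$.
\end{proof}

One generator would not suffice, since every continuous function on a plane arc
is a uniform limit of polynomials, by Lavrentiev's theorem. For the same reason
the dimension in the next corollary is the least possible. Here $P(\Gamma)$ is
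the closure of the polynomials in $C(\Gamma)$.

\begin{cor}
There is a polynomially convex arc $\Gamma\subseteq\C^2$ such that
$P(\Gamma)\ne C(\Gamma)$.
\end{cor}

\begin{proof}
The generators separate points, so $(z,w)$ is a homeomorphism of $[0,1]$ onto an
arc $\Gamma$, and it identifies $P(\Gamma)$ with $A$. The character space of
$P(\Gamma)$ is the polynomial hull of $\Gamma$, and $A$ is natural and
non-trivial.
\end{proof}

\begin{cor}
Every compact Hausdorff space which contains an arc carries a non-trivial,
natural, normal uniform algebra.
\end{cor}

\begin{proof}
Take the continuous functions whose restrictions to the arc belong to $A$, and
apply \cite[Lemma 1.6]{FH}.
\end{proof}

\section{Open questions}

Our use of Moore's theorem gives no control over lengths.

\begin{question}
If $X$ is a compact plane set with $R(X)\ne C(X)$, must $X$ contain a rectifiable
Jordan curve? Can all the holes in Theorem~\ref{main} be given rectifiable
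boundaries?
\end{question}

The algebra in Theorem~\ref{interval} was shown to be non-trivial by means of its
point derivations.

\begin{question}
Is there a non-trivial, natural uniform algebra on $[0,1]$ with no non-zero
bounded point derivations? Is there one for which every point is a peak point?
\end{question}

\begin{question}
Which metrisable continua containing no arc carry a non-trivial, natural uniform
algebra?
\end{question}

\end{document}
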